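\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H_\omega}
\newcommand{\Kc}{\mathcal K}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\psh}{\mathrm{PSH}}
\newcommand{\Ric}{\mathrm{Ric}\,}
\newcommand{\vep}{\varepsilon}
\newcommand{\ddbar}{\partial\bar\partial}

\title{Strong convergence and destabilizing rays\\ for the weak Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(X,\omega)$ be a compact connected K\"ahler manifold. We prove Donaldson's dichotomy for the weak (twisted) Calabi flow in the Mabuchi metric $d_2$. Every trajectory either $d_2$-converges to a minimizer of the K-energy, or is $d_2$-asymptotic, along subsequences, to a destabilizing geodesic ray. In the semistable case the ray consists of bounded potentials, so the non-uniform form of geodesic stability can be tested on bounded rays. We also show that the convergence statement is optimal in dimension at least three. In every K\"ahler class a generic trajectory never enters $\Ec^p$ for any $p>2$, and convergence can be arbitrarily slow. In particular, the weak Calabi flow is not smoothing.
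\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let
$$\Hc=\{u\in C^\infty(X):\ \omega_u:=\omega+i\ddbar u>0\}.$$
The Calabi flow $\dot c_t=S_{\omega_{c_t}}-\bar S$ is the negative gradient flow of the K-energy for Mabuchi's metric $d_2$ on $\Hc$. Donaldson \cite{do2} conjectured that a trajectory either converges to a constant scalar curvature K\"ahler (csc-K) potential, or diverges in a direction that destabilizes the K\"ahler class.

According to the recent preprint \cite{oai}, the smooth flow can become singular in finite time, even on projective space. A general form of the conjecture must therefore refer to a weak flow. Streets \cite{st1,st2} constructed one in the completion of $(\Hc,d_2)$, which Darvas \cite{da1} identified with the finite energy space $\Ec^2$. Berman, Darvas and Lu \cite{bdl} described this flow in terms of the extended K-energy. They allowed a twisting current
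\begin{equation}\label{eq:chi}
\chi=\beta+i\ddbar f\ge0,\qquad \beta\text{ smooth and closed},\quad f\in\psh(X,\beta),\quad e^{-f}\in L^1(X,\omega^n),
\end{equation}
and we work in the same generality. The twisted K-energy is denoted by $\Kc_\chi$.

Their main result on the flow \cite[Theorem 1.5]{bdl} is that a trajectory either $d_2$-diverges, or converges to a minimizer in the weaker metric $d_1$. They obtained $d_2$-convergence when the trajectory stays above a fixed element of $\Ec^2$ \cite[Proposition 6.4]{bdl}. For smooth $\chi$ they attached to a divergent trajectory a $d_1$-asymptotic ray in $\Ec^1$, assuming that minimizers are smooth or that $\chi>0$ \cite[Theorem 1.9]{bdl}. Smoothness of minimizers for $\chi=0$ was later proved by Chen and Cheng \cite{cc2}. Smooth convergence is known under additional curvature bounds, see for example \cite{lzz}.

The metric speed $\sigma(t)$ of a trajectory decreases to a limit $\sigma_\infty\ge0$. When $\sigma_\infty>0$, which is the unstable case, Xia \cite{xia} produced from the flow the optimal destabilizing ray in $\Ec^2$; see \cite{zh} for a construction without the flow. For $\chi=0$, Hisamoto \cite{hi} and Li--Wang \cite{lw} identified $\sigma_\infty^2$ with the infimum of the Calabi energy. These works do not give $d_2$-convergence, or a $d_2$-asymptotic ray, when $\sigma_\infty=0$. This case contains all csc-K classes, and also the semistable classes without a csc-K metric, such as those studied in \cite{tz}.

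\paragraph{The dichotomy in the Mabuchi metric.}
Our main result treats all cases, with no assumption on the initial potential or on automorphisms.

\begin{theorem}\label{thm:main}
Suppose $\chi$ satisfies \eqref{eq:chi}, and let $t\to c_t\in\Ec^2$ be a weak twisted Calabi flow trajectory.
\begin{itemize}
\item[(i)] If $\Kc_\chi$ has a minimizer in $\Ec^1$, then all minimizers are bounded, and $d_2(c_t,c_\infty)\to0$ for some minimizer $c_\infty$.
\item[(ii)] Otherwise $d_2(0,c_t)\to\infty$. Every sequence $t_j\to\infty$ has a subsequence along which the unit speed geodesics from $0$ to $c_{t_j}$ converge in $d_2$, locally uniformly, to a unit speed geodesic ray $s\to\ell_s\in\Ec^2$. Every such ray has the following properties.
\begin{itemize}
\item[(a)] $\AM(\ell_s)=0$, and $\Kc_\chi(\ell_s)$ is non-increasing and at most $\Kc_\chi(0)-\sigma_\infty s$.
\item[(b)] If $\mathbb R\ni s\to g_s\in\Ec^2$ is a unit speed geodesic line on which $\Kc_\chi$ is bounded above, then $d_2(\ell_s,g_s)\to\infty$ as $s\to\infty$.
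\item[(c)] If $\sigma_\infty=0$, then $\sup_X|\ell_s|\le Cs$ for some constant $C$.
\end{itemize}
\end{itemize}
\end{theorem}

For $\chi=0$ the limit in (i) is a smooth csc-K potential by \cite{cc2}. Property (b) excludes rays parallel to those generated by holomorphic vector fields with vanishing Futaki invariant. The base point $0$ plays no role in the convergence in (ii), see \cite[Chapter II.8]{bh}.

The theorem is not a formal consequence of convexity. Even in a Hilbert space, the gradient flow of a convex function can converge weakly without converging strongly \cite{bai}.

\paragraph{Geodesic stability.}
Donaldson \cite{do1} also conjectured that the absence of a csc-K metric is detected by a geodesic ray. Chen and Cheng \cite{cc2} found such a ray in $\Ec^1$. Darvas and Lu \cite{dl} proved the \emph{uniform} version of the conjecture for rays of $C^{1,\bar1}$ potentials, by an approximation that need not preserve a zero slope. Property (c) gives the non-uniform version for bounded rays.

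\begin{corollary}\label{cor:stab}
Let $\chi=0$. If $[\omega]$ contains no csc-K metric, then there is a unit speed geodesic ray of bounded potentials, with $\ell_0=0$ and $\AM(\ell_s)=0$, along which the K-energy is non-increasing and which satisfies (b).

In particular, suppose $X$ has no non-zero holomorphic vector fields. Then $[\omega]$ contains a csc-K metric if and only if $\lim_{s\to\infty}\Kc_0(\ell_s)/s>0$ for every non-constant geodesic ray of bounded potentials with $\ell_0=0$ and $\AM(\ell_s)=0$.
\end{corollary}

\paragraph{Failure of smoothing.}
One would like the convergence in Theorem \ref{thm:main}(i) to be smooth and exponentially fast. It was suggested in \cite[Section 1]{bdl} that every trajectory is smooth for $t>0$, and Huang \cite{hu} proved a result of this kind on two dimensional tori. In higher dimensions all of this fails, in every K\"ahler class.

\begin{theorem}\label{thm:sharp}
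Suppose $n\ge3$ and $\chi$ satisfies \eqref{eq:chi}.
\begin{itemize}
\item[(i)] For $c_0$ in a dense $G_\delta$ subset of $\Ec^2$, we have $c_t\notin\Ec^p$ for all $t\ge0$ and all $p>2$. In particular, $c_t$ is unbounded for every $t$.
\item[(ii)] Suppose $\Kc_\chi$ has a minimizer, and let $h(t)$ be any function tending to $0$ as $t\to\infty$. For a dense set of $c_0\in\Ec^2$, we have $d_2(c_t,c_\infty)\ge h(t)$ for all large $t$.
\end{itemize}
\end{theorem}

Thus $d_2$ cannot be replaced by any $d_p$ with $p>2$ in Theorem \ref{thm:main}(i). The initial potentials in Theorem \ref{thm:sharp} are singular. We do not decide whether a trajectory with \emph{smooth} initial potential is eventually smooth, or converges smoothly. Nor do we prove that the ray in Theorem \ref{thm:main}(ii) is unique when $\sigma_\infty=0$.

\paragraph{Method.}
We have to prevent $d_2$-mass from escaping into the regions where $c_t$ is very negative. We truncate $c_t$ at a level $-k$ by solving a Monge--Amp\`ere equation, at little cost in K-energy. We then use the truncations as test points in the evolution variational inequality. The errors made at different dyadic levels are almost orthogonal, and averaging over the levels gives uniform integrability.

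Several ingredients are borrowed. Comparison with auxiliary Monge--Amp\`ere equations, combined with De Giorgi iteration, is in the spirit of \cite{cc1,gpt}. The invariance of the distribution of the velocity along a geodesic is due to Berndtsson \cite{be}. The extraction of rays follows \cite{dh,bdl}. The scaling behind Theorem \ref{thm:sharp} is the one used in \cite{bhj} to rule out $L^p$-uniform K-stability for $p>n/(n-1)$.

\paragraph{Organization of the paper.}
Section \ref{sec:prelim} collects known facts. The truncations are constructed in Section \ref{sec:trunc}, and the functionals that measure the escape of mass are studied in Section \ref{sec:tails}. Theorem \ref{thm:main} and Corollary \ref{cor:stab} are proved in Section \ref{sec:large}, and Theorem \ref{thm:sharp} in Section \ref{sec:sing}.

\section{Preliminaries}\label{sec:prelim}

We write $V=\int_X\omega^n$ and $\MA(u)=V^{-1}\omega_u^n$. Integrals are over $X$ unless indicated. The letter $C$ denotes constants that may change from line to line. Unless stated otherwise, they depend only on $(X,\omega,\beta,f)$ and on their subscripts. The numbered constants $C_0,\dots,C_3$ are fixed.

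\subsection{The metric spaces $(\Ec^p,d_p)$}

The following facts are from \cite{da1,da2}. The completion of $(\Hc,d_p)$ is $(\Ec^p,d_p)$, and $d_p$ increases with $p$. The space $(\Ec^2,d_2)$ is CAT(0). Finite energy geodesics are decreasing limits of weak geodesics with smooth endpoints. They are $d_p$-geodesics, and they lie above all subgeodesics with the same endpoints. The Aubin--Mabuchi energy $\AM$ is affine along them and is $1$-Lipschitz for $d_1$. We have
\begin{equation}\label{eq:Ip}
\begin{gathered}
C_p^{-1}d_p(0,u)^p\le\int|u|^p\,(\MA(0)+\MA(u))\le C_p\,d_p(0,u)^p,\\
|\sup u|\le C(1+d_1(0,u)).
\end{gathered}
\end{equation}
If $u\le v\le z$, then
\begin{equation}\label{eq:order}
\begin{gathered}
d_1(u,v)=\AM(v)-\AM(u),\qquad d_p(u,v)\le d_p(u,z),\\
d_p(u,v)^p\le\int(v-u)^p\,\MA(u).
\end{gathered}
\end{equation}
The largest $\omega$-psh minorant $P(u,v)$ of $u,v\in\Ec^p$ lies in $\Ec^p$, and
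\begin{equation}\label{eq:P}
d_p(u,v)^p=d_p(u,P(u,v))^p+d_p(v,P(u,v))^p,\qquad d_p(P(u,z),P(v,z))\le d_p(u,v).
\end{equation}
An $L^1$-limit of a $d_p$-bounded sequence lies in $\Ec^p$ \cite[Proposition 2.7]{bdl}.

\subsection{Complex Monge--Amp\`ere equations}

We use the following facts about the class $\Ec$ of potentials with full mass; see \cite{gz} and \cite[Section 2.3]{bdl}.
\begin{itemize}
\item Every non-pluripolar probability measure equals $\MA(\psi)$ for some $\psi\in\Ec$.
\item (Comparison.) If $u,v\in\Ec$, then $\int_{\{u<v\}}\MA(v)\le\int_{\{u<v\}}\MA(u)$.
\item (Domination.) If $u,v\in\Ec$ and $v\le u$ almost everywhere for $\MA(u)$, then $v\le u$.
\item Let $\mu'$ be a finite non-zero non-pluripolar measure and $a>0$. The equation $\MA(v)=e^{av}\mu'$ has a solution $v\in\Ec^1$. Every $u\in\Ec$ with $\MA(u)\ge e^{au}\mu'$ satisfies $u\le v$.
\end{itemize}

\subsection{The twisted K-energy}

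Normalize $f$ so that $\nu=e^{-f}\MA(0)$ is a probability measure. Its density lies in $L^p$ for some $p>1$ \cite[Section 2.1]{bdl}. By H\"older's inequality and the uniform version of Skoda's theorem, there is $\alpha\in(0,1]$ with
\begin{equation}\label{eq:alpha}
\int e^{\alpha(\sup u-u)}\,d\nu\le C,\qquad u\in\psh(X,\omega).
\end{equation}
Let $\Ent(u)$ be the entropy of $\MA(u)$ relative to $\nu$. For a smooth closed $(1,1)$-form $\gamma$, put $\AM_\gamma(u)=(nV)^{-1}\sum_{j=0}^{n-1}\int u\,\gamma\wedge\omega_u^j\wedge\omega^{n-1-j}$. Up to an additive constant, the twisted K-energy is
$$\Kc(u):=\Kc_\chi(u)=\Ent(u)+\bar S_\chi\AM(u)-n\AM_{\Ric\omega-\beta}(u),$$
where the constant $\bar S_\chi$ makes $\Kc$ invariant under addition of constants.

By \cite[Theorem 4.7, Corollary 4.8]{bdl}, $\Kc$ is $d_1$-lsc and convex along finite energy geodesics. It has the same infimum on $\Hc$ and on $\Ec^1$. A $d_1$-bounded sequence on which $\Kc$ is bounded above has a $d_1$-convergent subsequence.

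\begin{lemma}\label{lem:energy}
For $u\in\Ec^1$ with finite entropy, $|\Kc(u)-\Ent(u)|\le C(1+d_1(0,u))$. If $v\in\Ec^1$ and $v\ge u$, then
$$\Kc(v)-\Kc(u)\le\Ent(v)-\Ent(u)+Cd_1(u,v)+C\Big(\int u\,(\MA(u)-\MA(v))\Big)_+.$$
\end{lemma}

\begin{proof}
Let $\gamma=\Ric\omega-\beta$. The functionals $\AM_{C\omega\pm\gamma}$ are monotone for large $C$. Hence
$$|\AM_\gamma(v)-\AM_\gamma(u)|\le C(\AM_\omega(v)-\AM_\omega(u)).$$
By definition, $n\AM_\omega(u)=(n+1)\AM(u)-\int u\,\MA(u)$. Since $v\ge u$, it follows that
$$n(\AM_\omega(v)-\AM_\omega(u))\le(n+1)d_1(u,v)+\int u\,(\MA(u)-\MA(v)).$$
This proves the second statement. The first follows from the same bounds with $v=\sup u$, together with \eqref{eq:Ip}.
\end{proof}

\subsection{The weak twisted Calabi flow}

The flow is the gradient flow of $\Kc$ in $(\Ec^2,d_2)$. We refer to \cite{may}, \cite[Theorems 2.4.15 and 4.0.4]{ags} and \cite[Section 6]{bdl} for the following facts. The flow is a continuous semigroup of contractions that commutes with addition of constants and preserves $\AM$. Along each trajectory $\Kc(c_t)$ is finite for $t>0$ and decreases to $\inf\Kc$. The slope
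$$\sigma(t)=\sup_{v\ne c_t}\frac{(\Kc(c_t)-\Kc(v))_+}{d_2(c_t,v)}$$
is finite and non-increasing for $t>0$. For almost every $t$ it equals the metric speed, and $\frac d{dt}\Kc(c_t)=-\sigma(t)^2$. Finally, if $v\in\Ec^2$ and $\Kc(v)<\infty$, then the evolution variational inequality holds:
\begin{equation}\label{eq:evi}
d_2(c_t,v)^2-d_2(c_s,v)^2\le2\int_s^t(\Kc(v)-\Kc(c_\tau))\,d\tau,\qquad 0\le s\le t.
\end{equation}

\section{Truncation of potentials with finite entropy}\label{sec:trunc}

Call a pair $(\varphi,r)$ \emph{admissible} if
$$\varphi\in\Ec^1,\qquad r\ge1,\qquad d_1(0,\varphi)\le r,\qquad\Kc(\varphi)\le r.$$
For such a pair write $\mu=\MA(\varphi)=e^F\nu$, and set
$$b(k)=\int_{\{\varphi\le-k\}}|\varphi|\,d\mu,\qquad H(\Lambda)=\int(F-\Lambda)_+\,d\mu.$$
By \eqref{eq:Ip}, Lemma \ref{lem:energy} and the bound $\int F_-\,d\mu\le1$, there is $C_0\ge1$ such that
\begin{equation}\label{eq:C0}
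\sup\varphi\le C_0r,\qquad 2\int(|\varphi|+|F|)\,d\mu\le C_0r.
\end{equation}
All constants in this section are independent of the admissible pair.

\subsection{Truncation at one level}

\begin{lemma}\label{lem:skoda}
Let $(\varphi,r)$ be admissible.
\begin{itemize}
\item[(i)] If $s\ge0$, $0<\vep<1$ and $\mu(\varphi<-s)<\vep^n$, then $\int e^{-\alpha(\varphi+s)/\vep}\,d\nu\le C$.
\item[(ii)] For each $A\ge1$ there is $C_A$ such that, for all $k\ge C_Ar$,
$$\int_{\{\varphi\le-k\}}(A|\varphi|-F)_+\,d\mu\le e^{-k}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $m=\mu(\varphi<-s)$. If $m=0$, then $\varphi\ge-s$ by domination, and we are done. Otherwise solve $\MA(\psi)=m^{-1}\mathbf 1_{\{\varphi<-s\}}\mu$ with $\sup\psi=0$. The set $U=\{\varphi<\vep\psi-s\}$ is contained in $\{\varphi<-s\}$. The comparison principle gives
$$\vep^nm^{-1}\mu(U)\le\int_U\MA(\vep\psi)\le\mu(U).$$
Hence $\mu(U)=0$, and $\varphi\ge\vep\psi-s$ by domination. Now apply \eqref{eq:alpha} to $\psi$.

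(ii) Take $\vep=\alpha/(A+2)$ and $s=C_0\vep^{-n}r$. By \eqref{eq:C0}, part (i) applies. Since $(a-F)_+e^F\le e^a$ for every real $a$, the integral in (ii) is at most
$$\int_{\{\varphi\le-k\}}e^{A|\varphi|}\,d\nu\le e^{-2k}\int e^{-(A+2)\varphi}\,d\nu\le Ce^{-2k+(A+2)s}.$$
This is at most $e^{-k}$ when $k/r$ is large.
\end{proof}

The Monge--Amp\`ere measure of $\max(\varphi,-k)$ may charge $\{\varphi=-k\}$, so this potential may have infinite entropy. The next lemma provides a substitute.

\begin{lemma}\label{lem:trunc}
There is $C_1\ge2C_0$ with the following property. Let $(\varphi,r)$ be admissible, $k\ge C_1r$ and $\Lambda\ge0$. Suppose the set $B=\{\varphi\le-k\}\cup\{F>\Lambda\}$ satisfies $k\mu(B)\le C_0r$. Then there is $v\in\psh(X,\omega)$ with $\max(\varphi,-k)\le v\le C_1r$ such that
\begin{align}
d_1(\varphi,v)&\le2\int_B(k+|\varphi|)\,d\mu,\label{eq:trunc1}\\
\Kc(v)-\Kc(\varphi)&\le\int_B\big(\Lambda-F+C(k+|\varphi|)\big)\,d\mu.\label{eq:trunc2}
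\end{align}
\end{lemma}

\begin{proof}
Put $m=\mu(B)\le1/2$ and $B^c=X\setminus B$. The measure $e^{-\varphi/k}\mathbf 1_{B^c}\mu$ is finite and non-zero, so we can solve
$$\MA(v)=\rho\,\mathbf 1_{B^c}\,\mu,\qquad\rho:=e^{(v-\varphi)/k}.$$
The potential $\max(\varphi,-k)$ is a subsolution. Hence $v\ge\max(\varphi,-k)$ and $\rho\ge1$. Comparing total masses, we get
\begin{equation}\label{eq:mass}
\int_{B^c}(\rho-1)\,d\mu=m,\qquad\text{and so}\qquad\int_{B^c}(v-\varphi)\,d\mu\le km.
\end{equation}

We first bound $v$ from above. Jensen's inequality gives $\int g\,d\mu\le\Ent(\varphi)+\log\int e^g\,d\nu$ for $g\ge0$. With \eqref{eq:alpha} and \eqref{eq:C0}, this yields $\int(\sup v-v)\,d\mu\le Cr$. Therefore
$$\mu(B^c)\sup v\le\int_{B^c}v\,d\mu+Cr\le km+\int|\varphi|\,d\mu+Cr\le Cr.$$
The last constant does not depend on $C_1$. We fix $C_1$ so large that $\sup v\le C_1r\le k$. Then $\rho\le e^2$ on $B^c$.

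By \eqref{eq:order} and \eqref{eq:mass},
$$d_1(\varphi,v)\le\int(v-\varphi)\,d\mu\le km+\int_B(k+|\varphi|)\,d\mu,$$
which gives \eqref{eq:trunc1}. On $B^c$ we have $-\varphi<k$, $F\le\Lambda$ and $\rho\log\rho\le e^2(\rho-1)$. Using \eqref{eq:mass} again, we obtain
$$\int\varphi\,(\mu-\MA(v))=\int_B\varphi\,d\mu-\int_{B^c}\varphi\,(\rho-1)\,d\mu\le\int_B(|\varphi|+k)\,d\mu$$
and
\begin{align*}
\Ent(v)-\Ent(\varphi)&=-\int_BF\,d\mu+\int_{B^c}\big((\rho-1)F+\rho\log\rho\big)\,d\mu\\
&\le\int_B(\Lambda-F+e^2)\,d\mu.
\end{align*}
Now \eqref{eq:trunc2} follows from Lemma \ref{lem:energy}.
\end{proof}

\subsection{Estimates for almost minimizers}

We measure the failure of $\varphi$ to be a minimizer by
$$\Gamma=\Gamma(\varphi,r)=\Kc(\varphi)-\inf\{\Kc(v):\ v\in\Ec^1,\ \varphi\le v\le C_1r\}\ge0.$$

\begin{proposition}\label{prop:decay}
For every admissible pair, every integer $N\ge1$ and all $\Lambda>0$,
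$$\max\big(H(\Lambda),b(\Lambda)\big)\le4\Gamma+C_N\,r\,(r/\Lambda)^N.$$
\end{proposition}

\begin{proof}
Let $\vep\in(0,1)$ be a constant to be chosen. Put $k=\vep\Lambda$, and suppose $\Lambda\ge C_\vep r$ with $C_\vep$ large. By \eqref{eq:C0}, the set $B=\{\varphi\le-k\}\cup\{F>\Lambda\}$ satisfies the hypothesis of Lemma \ref{lem:trunc}. Hence
$$-\Gamma\le\int_BQ\,d\mu,\qquad Q:=\Lambda-F+C(k+|\varphi|).$$
On $B\cap\{\varphi>-k\}$ we have $F>\Lambda$ and $|\varphi|\le k$, so $Q\le-(F-\Lambda)_++2Ck$. On $\{\varphi\le-k\}$ we have $\Lambda\le|\varphi|/\vep$. There, with $A=2/\vep+4C$,
$$Q+\tfrac12(F-\Lambda)_+\le\tfrac A2|\varphi|-F+\tfrac12F_+\le(A|\varphi|-F)_+.$$
Lemma \ref{lem:skoda}(ii) now gives
$$\tfrac12H(\Lambda)\le\Gamma+2Ck\,\mu(F>\Lambda)+e^{-k}.$$
We have $\mu(F>\Lambda)\le2H(\Lambda/2)/\Lambda$. Choosing $\vep$ with $8C\vep\le2^{-N-1}$, we arrive at
\begin{equation}\label{eq:rec}
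H(\Lambda)\le2\Gamma+2^{-N-1}H(\Lambda/2)+2e^{-\vep\Lambda},\qquad\Lambda\ge C_\vep r.
\end{equation}
If $M$ is large in terms of $N$, then $H(\Lambda)\le4\Gamma+Mr(r/\Lambda)^N$ for $\Lambda\le C_\vep r$, by \eqref{eq:C0}. We may also assume that $4e^{-\vep\Lambda}\le M\Lambda^{-N}$ for all $\Lambda>0$. Then \eqref{eq:rec} carries this bound from $\Lambda/2$ to $\Lambda$, so it holds for all $\Lambda$.

On $\{\varphi\le-\Lambda\}$ we have $|\varphi|\le(2|\varphi|-F)_++(F-\Lambda)_+$. By Lemma \ref{lem:skoda}(ii), $b(\Lambda)\le e^{-\Lambda}+H(\Lambda)$ for $\Lambda\ge Cr$. For smaller $\Lambda$, the bound on $b$ follows from \eqref{eq:C0}.
\end{proof}

\begin{proposition}\label{prop:bounded}
There is $C_2$ with the following property. If $(\varphi_j,r_j)$ are admissible and $\Gamma(\varphi_j,r_j)/r_j\to0$, then
$$\int_{\{\varphi_j<-C_2r_j\}}\MA(\varphi_j)\to0.$$
In particular, every minimizer of $\Kc$ in $\Ec^1$ is bounded.
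\end{proposition}

\begin{proof}
We attach the index $j$ to the objects defined by $(\varphi_j,r_j)$. Let
$$m(s)=\limsup_j\mu_j(\varphi_j<-sr_j).$$
By \eqref{eq:C0}, $m(s)\le C_0/s$. Suppose $m(s)<\vep^n<1$ and $\delta>0$. Set $L_j=\alpha\delta r_j/(2\vep)$ and $E_j=\{\varphi_j<-(s+\delta)r_j\}$. For large $j$, Lemma \ref{lem:skoda}(i) gives $\nu(E_j)\le Ce^{-2L_j}$. By Proposition \ref{prop:decay} with $N=2n-1$,
\begin{align*}
\mu_j(E_j)\le\mu_j(F_j>L_j)+e^{L_j}\nu(E_j)&\le\frac{2H_j(L_j/2)}{L_j}+Ce^{-L_j}\\
&\le\frac{8\Gamma_j}{L_j}+C\Big(\frac{r_j}{L_j}\Big)^{2n}.
\end{align*}
Let $j\to\infty$ and then $\vep^n\searrow m(s)$. We obtain $m(s+\delta)\le C\delta^{-2n}m(s)^2$ whenever $m(s)<1$.

Choose a uniform $s_0$ with $m(s_0)<1$ and $Cm(s_0)\le4^{-n}$, and put $s_{i+1}=s_i+2^{-i}$. By induction $m(s_i)\le4^{-ni}m(s_0)$. Thus $m(C_2)=0$ for $C_2=s_0+2$.

A minimizer $\varphi$ is admissible for some $r$, with $\Gamma=0$. Applying the result to the constant sequence gives $\mu(\varphi<-C_2r)=0$. By domination, $\varphi\ge-C_2r$.
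\end{proof}

\subsection{Truncation at all dyadic levels}

The important feature of the next estimate is that its right hand side does not depend on the number of levels.

\begin{proposition}\label{prop:dyadic}
There is $C_3>C_1$ with the following property. Let $(\varphi,r)$ be admissible, $k_0\ge C_3r$ and $k_i=2^ik_0$. Then there are $v_i\in\psh(X,\omega)$ with
$$-k_i\le v_i\le C_1r,\qquad d_1(\varphi,v_i)\le8b(k_i),$$
such that for every integer $R\ge1$,
$$\sum_{i=0}^{R-1}\big(\Kc(v_i)-\Kc(\varphi)\big)\le C\big(\Gamma+r(r/k_0)^4\big).$$
\end{proposition}

\begin{proof}
Put $x_i=b(k_i)/k_i$. Then $\mu(\varphi\le-k_i)\le x_i$, $x_{i+1}\le x_i/2$ and $x_0<1$. If $x_i=0$, then $\varphi\ge-k_i$ by domination, and we take $v_i=\varphi$.

Suppose $x_i>0$. Let $F^*(x)=\inf\{\Lambda\ge0:\mu(F>\Lambda)\le x\}$ be the decreasing rearrangement of $F_+$. Set
$$\Lambda_i=F^*(x_i),\qquad B_i=\{\varphi\le-k_i\}\cup\{F>\Lambda_i\}.$$
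Then $\mu(B_i)\le2x_i$, so $k_i\mu(B_i)\le2b(k_i)\le C_0r$. Since $|\varphi|\le k_i$ on $\{\varphi>-k_i\}$, we also have $\int_{B_i}(k_i+|\varphi|)\,d\mu\le4b(k_i)$.

Let $v_i$ be given by Lemma \ref{lem:trunc}. The bound on $d_1(\varphi,v_i)$ is \eqref{eq:trunc1}. On $B_i\cap\{\varphi>-k_i\}$ we have $\Lambda_i-F<0$. Hence \eqref{eq:trunc2} and Lemma \ref{lem:skoda}(ii) give, for $C_3$ large,
$$\Kc(v_i)-\Kc(\varphi)\le\int_{\{\varphi\le-k_i\}}(\Lambda_i-F+C|\varphi|)\,d\mu\le x_iF^*(x_i)+e^{-k_i}.$$
The intervals $(x_i/2,x_i]$ are disjoint and $F^*$ is non-increasing. Therefore
$$\sum_{i:\,x_i>0}x_iF^*(x_i)\le2\int_0^{x_0}F^*(x)\,dx\le2\big(k_0x_0+H(k_0)\big)=2\big(b(k_0)+H(k_0)\big).$$
We conclude by Proposition \ref{prop:decay} with $N=4$.
\end{proof}

\section{Tails of geodesic velocities}\label{sec:tails}

\subsection{Initial velocities and their first variation}

Let $u\in\Hc$ and $a\in\Ec^1$, and let $[0,1]\ni t\to\gamma_t$ be the finite energy geodesic from $u$ to $a$. The quotient $(\gamma_t-u)/t$ is non-decreasing in $t$, and we put
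$$\xi_u(a)=\inf_{0<t\le1}\frac{\gamma_t-u}{t}\le a-u.$$
The map $a\to\xi_u(a)$ is monotone and commutes with decreasing limits of smooth potentials. Moreover $\xi_u(u)=0$, $\xi_u(a+c)=\xi_u(a)+c$ for constants $c$, and $\xi_u(\gamma_s)=s\,\xi_u(a)$. For $a\in\Ec^p$,
\begin{equation}\label{eq:xi}
\int|\xi_u(a)|^p\,\MA(u)=d_p(u,a)^p,\qquad\int\xi_u(a)\,\MA(u)=\AM(a)-\AM(u).
\end{equation}
These identities hold for smooth $a$ by \cite{da2}, and in general by monotone convergence.

Since $\xi_u(P(a,a'))\le\min(\xi_u(a),\xi_u(a'))$, the second identity and \eqref{eq:P} give
\begin{equation}\label{eq:xiL1}
\int|\xi_u(a)-\xi_u(a')|\,\MA(u)\le\AM(a)+\AM(a')-2\AM(P(a,a'))=d_1(a,a').
\end{equation}

In the next lemma, \eqref{eq:sym} is due to Berndtsson \cite{be}, and \eqref{eq:var} for $\theta(x)=x^2$ is due to Chen \cite{ch}. Chen's argument gives both.

\begin{lemma}\label{lem:var}
Let $\theta\in C^1(\mathbb R)$ and $a\in\Hc$. For $u\in\Hc$ put $\Theta(u)=\int\theta(\xi_u(a))\,\MA(u)$. Then
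\begin{equation}\label{eq:sym}
\Theta(u)=\int\theta(-\xi_a(u))\,\MA(a).
\end{equation}
For every smooth curve $[0,1]\ni s\to u_s\in\Hc$,
\begin{equation}\label{eq:var}
\Theta(u_1)-\Theta(u_0)=-\int_0^1\!\!\int\theta'(\xi_{u_s}(a))\,\dot u_s\,\MA(u_s)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
The velocities involved are bounded, so by approximation we may assume that $\theta$ is smooth. Let $t\to U(t,s)$ be the $\vep$-geodesic from $u_s$ to $a$. In terms of the Mabuchi connection $D$, it solves
$$(D_tU_t)\,\MA(U)=\vep\,\MA(0),$$
where subscripts on $U$ denote partial derivatives. By \cite{ch}, $U$ is smooth, and $U_t$ and $U_s$ are bounded independently of $\vep$. For each $s$, $U$ converges in $C^1([0,1]\times X)$ to the weak geodesic as $\vep\to0$.

The operators $D_t,D_s$ are derivations with $D_sU_t=D_tU_s$. They satisfy $\partial_t\int g\,\MA(U)=\int D_tg\,\MA(U)$, and likewise in $s$. Hence $I(t,s)=\int\theta(U_t)\,\MA(U)$ satisfies $\partial_tI=O(\vep)$ and
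$$\partial_sI=\int\theta'(U_t)\,D_tU_s\,\MA(U)=\partial_t\int\theta'(U_t)\,U_s\,\MA(U)+O(\vep).$$
The first relation gives \eqref{eq:sym} in the limit. For \eqref{eq:var}, integrate the second over $[0,1]^2$, use that $U_s=0$ at $t=1$, and let $\vep\to0$.
\end{proof}

\subsection{The tail functionals}

For $u\in\Ec^1$ put $w_u=-\xi_0(u)$, so that $w_u\ge-u$. For $u\in\Ec^2$ and $k\ge0$, define
$$T(u,k)=\int(w_u-k)_+^2\,\MA(0).$$
By \eqref{eq:xi} and \eqref{eq:xiL1}, $d_2$-convergence of potentials implies convergence of $w_u$ in $L^1$ and convergence of its $L^2$ norm. So $u\to w_u\in L^2(\MA(0))$ is $d_2$-continuous, and so is $T(\cdot,k)$.

For smooth $u$, \eqref{eq:sym} gives $T(u,k)=\int(\xi_u(0)-k)_+^2\,\MA(u)$. By \eqref{eq:var}, the gradient of $T(\cdot,k)$ at $u$ has norm at most $2d_2(0,u)$. Hence $T(\cdot,k)$ is Lipschitz on bounded subsets of $\Ec^2$.

Since $w_{\max(u,-k)}\le k$, we also get from \eqref{eq:xiL1} and \eqref{eq:order} that
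\begin{equation}\label{eq:wtail}
\int(w_u-k)_+\,\MA(0)\le d_1(u,\max(u,-k))\le\int_{\{u<-k\}}|u|\,\MA(u).
\end{equation}

The next lemma compares $T(\cdot,k)$ with the squared distance to a truncation. It expresses the almost orthogonality of the errors at different dyadic levels.

\begin{lemma}\label{lem:orth}
Let $k_0>0$ and $k_i=2^ik_0$. Suppose $\varphi\in\Ec^2$ satisfies $\sup\varphi<k_0$, and $v_i\in\psh(X,\omega)$ satisfy $-k_i\le v_i<k_i$ for $0\le i<R$. Put
$$\Psi(u)=\sum_{i<R}\big(T(u,k_i)-d_2(u,v_i)^2\big).$$
Then
$$\limsup_{d_2(u,\varphi)\to0}\frac{|\Psi(u)-\Psi(\varphi)|}{d_2(u,\varphi)}\le6\Big(\sum_{i<R}k_i\,d_1(\varphi,v_i)\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Assume first that $v_i\in\Hc$. By Lemma \ref{lem:var}, the gradient of $\Psi$ at $u\in\Hc$ is $2\sum_i\zeta_i$, where
$$\zeta_i=\xi_u(v_i)-(\xi_u(0)-k_i)_+.$$
Suppose $\sup u<k_0$. Since $|v_i|\le k_i$ and $v_i\ge u-2k_i$, monotonicity gives
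$$|\xi_u(v_i)-\xi_u(0)|\le k_i,\qquad\xi_u(v_i)\ge-2k_i.$$
Where $\xi_u(v_i)\le0$, it follows that $\zeta_i=\xi_u(v_i)$. Elsewhere $0\le\zeta_i\le\min(\xi_u(v_i),2k_i)$. In both cases $|\zeta_i|\le\min(|\xi_u(v_i)|,2k_i)$. Using \eqref{eq:xi}, we get
$$\int\Big(\sum_i\zeta_i\Big)^2\MA(u)\le2\sum_i\Big(\sum_{j\le i}2k_j\Big)\int|\zeta_i|\,\MA(u)\le8\sum_ik_i\,d_1(u,v_i).$$

By Hartogs' lemma, $\sup u<k_0$ on the $d_2$-ball of radius $4\delta$ about $\varphi$ when $\delta$ is small. Two smooth potentials $u,u'$ in the ball of radius $\delta$ are joined by almost minimizing smooth curves inside the larger ball. Therefore
$$|\Psi(u)-\Psi(u')|\le6\Big(\sum_ik_i\big(d_1(\varphi,v_i)+4\delta\big)\Big)^{1/2}d_2(u,u').$$
By continuity this holds for all $u,u'\in\Ec^2$ in the smaller ball. It extends to general $v_i$ by decreasing smooth approximation, since the approximants eventually take values in $[-k_i,k_i)$. Now take $u'=\varphi$ and let $\delta\to0$.
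\end{proof}

\begin{lemma}\label{lem:kk}
Suppose $u_j\in\Ec^2$, $d_1(u_j,u)\to0$, and the functions $w_{u_j}^2$ are uniformly integrable with respect to $\MA(0)$. Then $u\in\Ec^2$ and $d_2(u_j,u)\to0$.
\end{lemma}

\begin{proof}
The sequence is $d_2$-bounded by \eqref{eq:xi}, so $u\in\Ec^2$. By \eqref{eq:xiL1} and uniform integrability, $w_{u_j}\to w_u$ in $L^2$. Hence $d_2(0,u_j)\to d_2(0,u)$.

The midpoints $m_j$ of the geodesics from $u$ to $u_j$ converge to $u$ in $d_1$. By \eqref{eq:xi}, \eqref{eq:xiL1} and Fatou's lemma, $\liminf d_2(0,m_j)\ge d_2(0,u)$. The CAT(0) inequality
$$\tfrac14d_2(u_j,u)^2\le\tfrac12d_2(0,u_j)^2+\tfrac12d_2(0,u)^2-d_2(0,m_j)^2$$
finishes the proof.
\end{proof}

\section{Large time behaviour of the weak twisted Calabi flow}\label{sec:large}

Fix a trajectory $t\to c_t$. Shifting time by $1$ does not affect Theorem \ref{thm:main}, so we assume that $\Kc(c_0)$ and $\sigma(0)$ are finite. In this section $C$ may also depend on $\sigma(0)$. Put
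$$r(t)=1+|\Kc(c_0)|+d_2(0,c_t)+d_2(c_0,c_t).$$

Take $v=c_t$ in \eqref{eq:evi}. This shows that $d_2(c_s,c_t)\le d_2(c_0,c_t)$ for $s\le t$, and that
$$2\int_0^ts\,\sigma(s)^2\,ds=2\int_0^t\big(\Kc(c_s)-\Kc(c_t)\big)\,ds\le d_2(c_0,c_t)^2.$$
Write $r=r(t)$. Monotonicity of $\sigma$, and the Cauchy--Schwarz inequality on $[r,t]$ when $t>r$, give
\begin{equation}\label{eq:length}
t\,\sigma(t)\le r,\qquad\int_0^t\sigma(s)\,ds\le r\,\sigma(0)+r\sqrt{\log(1+t/r)}.
\end{equation}

For $s\le t$ we have $d_2(0,c_s)\le r$, so $(c_s,r)$ is admissible. If $c_s\le v\le C_1r$, then $v\in\Ec^2$ and $d_2(c_s,v)\le d_2(c_s,C_1r)\le Cr$ by \eqref{eq:order}. The definition of the slope now yields
\begin{equation}\label{eq:gap}
\Gamma(c_s,r)\le Cr\,\sigma(s),\qquad 0\le s\le t.
\end{equation}

\begin{proposition}\label{prop:flux}
Let $t\ge0$, $r=r(t)$ and $k_0\ge C_3r$. For every integer $R\ge1$,
$$T(c_t,2^Rk_0)\le T(c_0,k_0)+\frac{Cr}{R}\Big(\int_0^t\sigma(s)\,ds+t\,(r/k_0)^4\Big).$$
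\end{proposition}

\begin{proof}
Let $k_i=2^ik_0$ and $\Phi(u)=\sum_{i<R}T(u,k_i)$. The function $s\to\Phi(c_s)$ is Lipschitz on $[0,t]$. We estimate its upper right derivative $D^+$ at a fixed time $s<t$.

Apply Proposition \ref{prop:dyadic} to $(\varphi,r)$ with $\varphi=c_s$. Keep the resulting potentials $v_i$ fixed, and write
$$\Phi=\Psi+\sum_{i<R}d_2(\cdot,v_i)^2$$
as in Lemma \ref{lem:orth}. By \eqref{eq:Ip},
$$\sum_ik_i\,d_1(\varphi,v_i)\le8\sum_ik_i\,b(k_i)\le16\int\varphi^2\,\MA(\varphi)\le Cr^2.$$
Since $d_2(c_{s+h},c_s)\le h\sigma(s)$, Lemma \ref{lem:orth} gives $D^+\Psi(c_s)\le Cr\sigma(s)$. By \eqref{eq:evi}, Proposition \ref{prop:dyadic} and \eqref{eq:gap},
$$D^+\sum_{i<R}d_2(c_s,v_i)^2\le2\sum_{i<R}\big(\Kc(v_i)-\Kc(c_s)\big)\le Cr\big(\sigma(s)+(r/k_0)^4\big).$$
Thus $D^+\Phi(c_s)\le Cr(\sigma(s)+(r/k_0)^4)$ for every $s<t$. Integrate over $[0,t]$, and use $\Phi(c_t)\ge R\,T(c_t,2^Rk_0)$ and $\Phi(c_0)\le R\,T(c_0,k_0)$.
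\end{proof}

By \eqref{eq:length}, the length of the trajectory exceeds $r$ by at most the square root of a logarithm. There is room to average over logarithmically many levels, and this is enough.

\begin{theorem}\label{thm:ui}
For all $\lambda\ge\max(C_3,4)$ and all $t\ge0$,
\begin{equation}\label{eq:ui}
T(c_t,\lambda^5r(t))\le T(c_0,\lambda)+\frac{C\,r(t)^2}{\sqrt{\log\lambda}}.
\end{equation}
Consequently, the functions $(w_{c_t}/r(t))^2$, $t\ge0$, are uniformly integrable.
\end{theorem}

\begin{proof}
Put $r=r(t)$ and $q=1+t/r$. Choose
$$k_0=\lambda q^{1/4}r,\qquad R=\lfloor\log_2(\lambda q^{1/4})\rfloor,\qquad k'=\lambda^2q^{1/2}r.$$
Then $2^Rk_0\le k'$, $t(r/k_0)^4\le r$ and $R\ge C^{-1}\log(\lambda q)$. Proposition \ref{prop:flux} and \eqref{eq:length} give
$$T(c_t,k')\le T(c_0,\lambda)+Cr^2\,\frac{1+\sqrt{\log q}}{\log(\lambda q)}\le T(c_0,\lambda)+\frac{Cr^2}{\sqrt{\log\lambda}}.$$
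If $k'\le\lambda^5r$, this proves \eqref{eq:ui}.

Otherwise $q>\lambda^6$, and $\sigma(t)\le r/t\le2/q$ by \eqref{eq:length}. Using \eqref{eq:wtail}, Proposition \ref{prop:decay} and \eqref{eq:gap}, we get
\begin{align*}
T(c_t,\lambda^5r)-T(c_t,k')&=2\int_{\lambda^5r}^{k'}\int(w_{c_t}-k)_+\,\MA(0)\,dk\\
&\le Cr\int_{\lambda^5r}^{k'}\big(\sigma(t)+(r/k)^4\big)\,dk\\
&\le Cr^2\big(\lambda^2q^{-1/2}+\lambda^{-15}\big)\le Cr^2/\lambda.
\end{align*}
So \eqref{eq:ui} holds in this case as well. The last statement follows because $T(c_0,\lambda)\to0$ as $\lambda\to\infty$, and $w_{c_t}\ge-\sup c_t\ge-C_0r(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step 1: trajectories with a bounded subsequence.}
Suppose $d_2(0,c_{t_j})$ is bounded for some $t_j\to\infty$. After passing to a subsequence, $c_{t_j}$ converges in $d_1$ to some $c_\infty$. This is a minimizer in $\Ec^1$, because $\Kc$ is lsc and $\Kc(c_t)\to\inf\Kc$.

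The numbers $r(t_j)$ are bounded. By Theorem \ref{thm:ui} and Lemma \ref{lem:kk}, $c_\infty\in\Ec^2$ and $d_2(c_{t_j},c_\infty)\to0$. By \eqref{eq:evi}, $t\to d_2(c_t,c_\infty)$ is non-increasing. Hence it tends to $0$.

If $\Kc$ has a minimizer in $\Ec^1$, it is bounded by Proposition \ref{prop:bounded}, so it lies in $\Ec^2$. By \eqref{eq:evi} the trajectory is then $d_2$-bounded, and (i) follows. If there is no minimizer, the argument above shows that $l_t:=d_2(0,c_t)\to\infty$. We assume this from now on. Note that $r(t)\le3l_t$ for large $t$.

\textbf{Step 2: the rays, and property (a).}
Let $[0,l_t]\ni s\to u_s^t$ be the unit speed geodesic from $0$ to $c_t$. We have
$$\Kc(c_0)-\Kc(c_t)=\int_0^t\sigma(\tau)^2\,d\tau\ge\sigma_\infty\,d_2(c_0,c_t).$$
By convexity of $\Kc$, for each fixed $s$,
\begin{equation}\label{eq:slope}
\limsup_{t\to\infty}\Kc(u_s^t)\le\Kc(0)-\sigma_\infty s.
\end{equation}
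So every sequence $t_j\to\infty$ has a subsequence along which $u_s^{t_j}$ converges in $d_1$ for all rational $s\ge0$.

Since $w_{u_s^t}=s\,w_{c_t}/l_t$, Theorem \ref{thm:ui} and Lemma \ref{lem:kk} show that the convergence holds in $d_2$. The curves are $1$-Lipschitz, so they converge locally uniformly to a unit speed geodesic ray $\ell$ in $\Ec^2$. It is a finite energy geodesic, because geodesics in a CAT(0) space are unique.

Now let $\ell$ be any such limit. The bound in (a) follows from \eqref{eq:slope} and lower semicontinuity. A convex function that is bounded above on $[0,\infty)$ is non-increasing. Finally, $\AM(u_s^t)=s\,\AM(c_0)/l_t\to0$.

\textbf{Step 3: property (b).}
Suppose $\Kc\le M$ on the line $g$. Consider the Busemann function
$$\mathbf b(u)=\lim_{\tau\to\infty}\big(d_2(u,g_{-\tau})-\tau\big).$$
It is convex and $1$-Lipschitz, and $\mathbf b(g_s)=s$. By \eqref{eq:evi},
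$$d_2(c_t,g_{-\tau})^2-d_2(c_0,g_{-\tau})^2\le2t\,(M-\Kc(c_t)).$$
Dividing by $2\tau$ and letting $\tau\to\infty$ gives $\mathbf b(c_t)\le\mathbf b(c_0)$. By convexity and continuity, $\mathbf b(\ell_s)\le\mathbf b(0)$. Hence $d_2(\ell_s,g_s)\ge s-\mathbf b(0)$.

\textbf{Step 4: property (c).}
By convexity in $s$ we have $u_s^t\le s\,c_t/l_t\le3C_0s$ for large $t$, so $\ell_s\le3C_0s$.

Suppose $\sigma_\infty=0$. By \eqref{eq:gap}, $\Gamma(c_t,r(t))/r(t)\to0$. Apply \eqref{eq:wtail}, the Cauchy--Schwarz inequality, \eqref{eq:Ip} and Proposition \ref{prop:bounded}. This gives
$$\frac1{r(t)}\int(w_{c_t}-C_2r(t))_+\,\MA(0)\le C\Big(\int_{\{c_t<-C_2r(t)\}}\MA(c_t)\Big)^{1/2}\to0.$$
By \eqref{eq:xiL1}, $w_{\ell_s}\le3C_2s$ almost everywhere. Therefore $\ell_s\ge-w_{\ell_s}\ge-3C_2s$ almost everywhere. As $\ell_s$ is $\omega$-psh, this bound holds everywhere.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stab}]
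Minimizers in $\Ec^1$ are smooth csc-K potentials \cite{cc2}. So if there is no csc-K metric, Theorem \ref{thm:main}(ii) applies. If $\sigma_\infty=0$, it provides the required ray.

If $\sigma_\infty>0$, the ray has negative asymptotic K-energy slope. By \cite[Theorem 1.5]{dl}, a ray in $\Ec^2$ can be approximated by rays of bounded potentials with converging slopes. So there is a bounded ray from $0$ with negative slope, and by convexity the K-energy decreases along it. We subtract a linear function of $s$ and rescale, to arrange $\AM(\ell_s)=0$ and unit speed.

This ray satisfies (b). Indeed, the convex function $\Kc$ is constant on any line on which it is bounded above. Rays at bounded distance from each other have the same slope \cite[Lemma 4.10]{dl}. So the convex function $s\to d_2(\ell_s,g_s)$ is unbounded, and it tends to infinity.

For the converse in the last statement, suppose there is a csc-K metric and there are no non-zero holomorphic vector fields. By \cite{bdl2}, there are $\delta,C>0$ with $\Kc\ge\delta\,d_1(0,\cdot)-C$ on $\{\AM=0\}$. Hence all the slopes in question are positive.
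\end{proof}

\section{Persistence of singularities}\label{sec:sing}

Fix $x_0\in X$. Choose $A\ge1$ and an $A\omega$-psh function $G\le-1$ that is smooth away from $x_0$ and equals $\log|z|^2$ in a coordinate ball centered at $x_0$. Constants may now depend on $G$. For $0<\vep\le1/(2A)$ and $L$ larger than a fixed constant, put
$$v_{\vep,L}=\vep\log(e^G+e^{-L})\in\Hc.$$
Then $v_{\vep,L}\le0$ and $0\le v_{\vep,L}-\vep\max(G,-L)\le\vep$.

\begin{lemma}\label{lem:bubble}
The potential $v=v_{\vep,L}$ satisfies
\begin{gather*}
C^{-1}\vep^{1+n/2}L\le d_2(0,v)\le C(\vep+\vep^{1+n/2}L),\\
d_1(0,v)\le C(\vep+\vep^{n+1}L),\qquad\Kc(v)\le C(1+\vep^nL).
\end{gather*}
\end{lemma}

\begin{proof}
Outside the coordinate ball, $v/\vep$ is uniformly bounded in $C^2$. Inside it, $\omega_v=\omega+\vep\Omega$, where
$$0\le\Omega:=i\ddbar\log(|z|^2+e^{-L})\le C(|z|^2+e^{-L})^{-1}\omega.$$
Therefore
$$\vep^n\Omega^n\le\omega_v^n\le\vep^n\Omega^n+C|z|^{2-2n}\omega^n.$$
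By scaling, the total mass of $\Omega^n$ is bounded, and its mass on $\{|z|^2\le e^{-L}\}$ is a positive constant. On this small ball $|v|\ge\vep(L-1)$. On all of $X$,
$$|v|\le\vep\min(L,|G|),\qquad\log(\omega_v^n/\omega^n)\le C+n\min(L,|G|).$$
Moreover, $|G|^2|z|^{2-2n}$ is integrable near $x_0$, and $f$ is bounded above. The estimates now follow from \eqref{eq:Ip} and Lemma \ref{lem:energy}.
\end{proof}

For $u\in\Ec^2$ and $a>0$, put
$$\delta(u,a)=\inf\{d_2(u,u'):\ u'\in\Hc,\ |u'|\le a\}.$$
The next result says that a well of slope $\vep$ and depth $D$ survives for a time of order $\vep D$.

\begin{proposition}\label{prop:persist}
There is $\kappa>0$ with the following property. Let $0<\vep\le1/(2A)$ and $D>0$, and suppose $c_0\in\Ec^2$ satisfies $c_0\le\max(\vep G,-D)$. Then
$$\delta(c_t,\kappa D)\ge\kappa D\vep^{n/2}\qquad\text{for }0\le t\le\kappa\vep D.$$
\end{proposition}

\begin{proof}
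By continuity we may assume $t>0$. Fix $u'\in\Hc$ with $|u'|\le\kappa D$. Let $v=v_{\vep,L}$ and $l=d_2(0,v)$. We will let $L\to\infty$, and $O(1)$ denotes quantities that stay bounded in this limit.

Let $[0,1]\ni s\to\gamma_s$ be the geodesic from $0$ to $v$. The curve $s\to\max(v,-s\vep L)$ is a subgeodesic with the same endpoints. For $s=D/(\vep L)$ we therefore have $\gamma_s\ge\max(v,-D)\ge c_0$. Thus $P(c_0,\gamma_s)=c_0$, and also $P(0,v)=v$. By \eqref{eq:P},
\begin{align*}
d_2(c_0,v)^2&=d_2(P(c_0,\gamma_s),P(c_0,v))^2+d_2(P(0,v),P(c_0,v))^2\\
&\le(1-s)^2l^2+d_2(0,c_0)^2.
\end{align*}
By Lemma \ref{lem:bubble}, $s^2l^2=O(1)$ and $sl^2\ge C^{-1}D\vep^{n+1}L$. Since $\Kc(c_t)$ is finite, \eqref{eq:evi} and Lemma \ref{lem:bubble} give
\begin{equation}\label{eq:up}
d_2(c_t,v)^2\le l^2-C^{-1}D\vep^{n+1}L+Ct\vep^nL+O(1).
\end{equation}

For a lower bound, apply \eqref{eq:var} with $\theta(x)=x^2$ to the segment $\tau\to\tau u'$. Together with \eqref{eq:xi}, this gives
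$$d_2(u',v)^2\ge l^2-2\kappa D\,(d_1(0,v)+\kappa D).$$
By the triangle inequality and Lemma \ref{lem:bubble},
\begin{equation}\label{eq:down}
\begin{aligned}
d_2(c_t,v)^2&\ge d_2(u',v)^2-2d_2(c_t,u')\,d_2(u',v)\\
&\ge l^2-C\kappa D\vep^{n+1}L-C\,d_2(c_t,u')\,\vep^{1+n/2}L-O(1).
\end{aligned}
\end{equation}
Compare \eqref{eq:up} with \eqref{eq:down}, divide by $\vep^{1+n/2}L$, and let $L\to\infty$. For $t\le\kappa\vep D$ we obtain
$$C\,d_2(c_t,u')\ge(C^{-1}-2C\kappa)\,D\vep^{n/2}.$$
This proves the claim when $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Let $h(t)\to0$ be given. For small $\vep_j>0$, put
$$D_j=2^{-j}\vep_j^{-n/2},\qquad\tau_j=\kappa\vep_jD_j=\kappa2^{-j}\vep_j^{1-n/2}.$$
Because $n\ge3$, we can choose $\vep_j\le2^{-j}/(2A)$ so small that:
\begin{itemize}
\item $D_j\ge2^{j^2}$;
\item the sequence $\tau_j$ increases to infinity;
\item $h(t)\le\kappa2^{-j-1}$ for all $t\ge\tau_j$.
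\end{itemize}
Let $\psi_j=v_{\vep_j,D_j/\vep_j}-\vep_j$. Then $\psi_j\le\max(\vep_jG,-D_j)\le0$, and $d_2(0,\psi_j)\le C2^{-j}$ by Lemma \ref{lem:bubble}.

Let $u\in\Hc$. As the flow commutes with addition of constants, we may assume that $u\le0$. Fix $J$, and define $u_J=u$ and $u_{j+1}=P(u_j,\psi_j)$ for $j\ge J$. Since $u_j=P(u_j,0)$, \eqref{eq:P} gives $d_2(u_j,u_{j+1})\le C2^{-j}$. So $u_j$ decreases to some $c_0\in\Ec^2$ with $d_2(u,c_0)\le C2^{-J}$. The initial potentials obtained in this way, together with their translates by constants, are dense in $\Ec^2$.

We have $c_0\le\psi_j$ for all $j\ge J$. Proposition \ref{prop:persist} gives
\begin{equation}\label{eq:persist}
\delta(c_t,\kappa D_j)\ge\kappa2^{-j}\qquad\text{for }j\ge J,\ 0\le t\le\tau_j.
\end{equation}

Suppose $c_t\in\Ec^p$ for some $t$ and some $p>2$. For large $a$, the potential $\max(c_t,-a)$ is a $d_2$-limit of elements of $\Hc$ bounded by $2a$. By \eqref{eq:order},
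$$\delta(c_t,2a)^2\le\int_{\{c_t<-a\}}c_t^2\,\MA(c_t)\le a^{2-p}\int|c_t|^p\,\MA(c_t).$$
Taking $2a=\kappa D_j\ge\kappa2^{j^2}$ and letting $j\to\infty$ contradicts \eqref{eq:persist}. Thus the set of initial potentials in (i) is dense.

The complement of this set is the union, over integers $m\ge1$, of the sets
$$Z_m=\{c_0:\ c_t\in\Ec^{2+1/m}\text{ and }d_{2+1/m}(0,c_t)\le m\text{ for some }t\in[0,m]\}.$$
Closed $d_p$-balls about $0$ are $d_2$-closed, by \cite[Proposition 2.7]{bdl}, \eqref{eq:xi}, \eqref{eq:xiL1} and Fatou's lemma. Since the semigroup is continuous, each $Z_m$ is closed. This proves (i).

In the situation of (ii), the limit $c_\infty$ is bounded by Theorem \ref{thm:main}. Hence $\delta(c_\infty,\kappa D_j)=0$ for large $j$. For such $j$ and $t\in[\tau_j,\tau_{j+1}]$, \eqref{eq:persist} gives
$$d_2(c_t,c_\infty)\ge\delta(c_t,\kappa D_{j+1})\ge\kappa2^{-j-1}\ge h(t).$$
This proves (ii).
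\end{proof}

\end{document}
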